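\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newtheorem*{question}{Question}

\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\newcommand{\K}{\mathrm{K}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
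\newcommand{\Fr}{\mathsf{F}}
\newcommand{\Ve}{\mathsf{V}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{The Lichtenbaum--Quillen range for\\ truncated Brown--Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At every prime and height, the map $\K(\BPn)_{(p)}\to L^f_{n+1}\K(\BPn)_{(p)}$ is bijective on homotopy groups in all positive degrees, and is not surjective in degree zero. This answers a question of Hahn and Wilson. The same range holds for regular local $\BPn$-algebras, and for smooth algebras it shifts by at most the relative dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is devoted to the following result.

\begin{thm*}
For every prime $p$ and every $n\ge 0$, the map
\[
\pi_i\K(\BPn)_{(p)}\to \pi_iL^f_{n+1}\K(\BPn)_{(p)}
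\]
is bijective for all $i\ge 1$. For $i=0$ it is injective, and its cokernel contains $\Q_p/\Z_p$.
\end{thm*}

Hahn and Wilson \cite{HW} constructed $\E_3$ forms of $\BPn$, proved that this map is bijective for $i\gg0$, and asked for the exact range. The answer depends on neither $p$ nor $n$. Every positive-degree $K$-group of $\BPn$ is therefore visible after chromatic localization.

\subsection*{Effective Redshift}

The classical Lichtenbaum--Quillen conjecture comes with a range. For a field of characteristic zero, $K$-theory agrees with its localization $L_1\K$ above a degree determined by the virtual cohomological dimension; see \cite{RO,CM}. The formulation in terms of chromatic localization is Waldhausen's \cite{Wal}. The range matters in practice, since it says which $K$-groups can be computed by descent.

Ausoni and Rognes found the analogous phenomenon one height up, in their computation of the $K$-theory of the Adams summand modulo $(p,v_1)$ \cite{AR}. At a general height, \cite{HW} shows that $F\otimes\TR(\BPn)$ is bounded when $F$ is a finite complex of type $n+2$. The argument passes to unspecified powers of a $v_{n+1}$ self-map, and gives no value for the bound. More recently, Angelini-Knoll \cite{AK} computed the syntomic cohomology modulo $(p,v_1,\dots,v_n)$ of all $\E_1$-$\mathrm{MU}$-algebra forms of $\BPn$, and deduced the Lichtenbaum--Quillen, telescope and redshift statements for them.

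The degrees that occur in such computations grow exponentially with $n$, and one might expect the range to do the same. We will see that this growth is accounted for exactly by the dimension of $F$.

\subsection*{Main Results}

Our arguments apply to the following class of rings, a local version of the regular ring spectra of Barwick and Lawson \cite{BL}.

\begin{defn}
A connective, $p$-local $\E_1$-ring $R$ is \textbf{regular local} if each group $\pi_i(R/p)$ is finite, the ring $(\pi_0R)/p$ is local with residue field $\Fp$, and $\Fp$ is perfect as a left $R$-module. Following Mahowald and Rezk \cite{MR}, we say that $R$ has \textbf{fp-type at most $n$} if $F\otimes R$ is bounded for $F$ of type $n+1$.
\end{defn}

\begin{example}
The rings $\BPn$ and $\BPn^\wedge_p$ are regular local of fp-type at most $n$. So is any quotient of $\BPn$ by a subset of $\{p,v_1,\dots,v_n\}$, such as the connective Morava $K$-theory $k(n)$. These quotients admit $\E_1$-$\BPn$-algebra structures by \cite{HWq}.
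\end{example}

\begin{thm}[Lichtenbaum--Quillen Range]\label{thm:range}
Let $R$ be a regular local $\E_1$-$\BPn$-algebra of fp-type at most $n$. Then the fiber of
\[
\TC(R)\to L^f_{n+1}\TC(R)
\]
has no homotopy in degrees $\ge0$, and its $\pi_{-1}$ contains $\Q_p/\Z_p$. The same holds for $\K(R)_{(p)}$, provided that $\pi_0R$ is $\Z_{(p)}$ or is commutative and $p$-complete.
\end{thm}

Taking $R=\BPn$ gives the opening theorem. Because the range is uniform in $n$, it also says something at infinite height. The map $\mathrm{BP}\to\BPn$ is an isomorphism on $K$-groups through degree $2p^{n+1}-2$, so we obtain:

\begin{cor}
For $1\le i\le 2p^{n+1}-2$, we have $\K_i(\mathrm{BP})_{(p)}\cong\pi_iL^f_{n+1}\K(\BPn)_{(p)}$.
\end{cor}

The proof of Theorem \ref{thm:range} has three steps. The first is an exact form of the Segal conjecture, proved in \S\ref{sec:segal}. We write $\dim F$ for the highest degree in which a finite complex $F$ has mod $p$ homology.

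\begin{thm}[Segal Range]\label{thm:segal}
Let $R$ be regular local, and let $F$ be a finite complex of positive type with $F\otimes R$ bounded. Then the highest nonzero homotopy group of the fiber of
\[
F\otimes\varphi\colon F\otimes\THH(R)\to F\otimes\THH(R)^{tC_p}
\]
lies in degree $\dim F-3$.
\end{thm}

The second step, in \S\ref{sec:tr}, is a statement about cyclotomic spectra. It turns an unspecified bound on $\TR$ into the best possible one.

\begin{thm}[From Frobenius to $\TR$]\label{thm:tr}
Let $X$ be a bounded below $p$-typical cyclotomic spectrum. Suppose that $\TR(X)$ is bounded above, and that $\pi_*\TR(X)$ is killed by a power of $p$. If the fiber of $\varphi\colon X\to X^{tC_p}$ is $e$-truncated, then $\TR(X)$ is $(e+2)$-truncated.
\end{thm}

Together these bound $F\otimes\TC(R)$ by $\dim F-1$. The third step, in \S\ref{sec:transfer}, shows that this bound is attained by a class that comes from the residue field.

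\begin{thm}[Top Class]\label{thm:top}
Let $R$ be regular local, and let $F$ be a finite complex of positive type such that $F\otimes R$ and $F\otimes\TR(R)$ are bounded. Put $d=\dim F$. Then $F\otimes\TR(R)$ and $F\otimes\TC(R)$ are $(d-1)$-truncated, and the transfer induces an injection
\[
0\neq H_{d-1}(F;\Z_p)\cong\pi_{d-1}(F\otimes\TC(\Fp))\longrightarrow\pi_{d-1}(F\otimes\TC(R)).
\]
\end{thm}

We deduce Theorem \ref{thm:range} in \S\ref{sec:lq}, by writing the fiber of $S^0\to L^f_{n+1}S^0$ as a colimit of complexes of dimension $0$. There we also treat algebras of positive relative dimension.

\begin{thm}[Smooth Algebras]\label{thm:smooth}
Let $R$ be a connective $\E_1$-$\BPn$-algebra such that $R\otimes_{\BPn}\Fp$ is a discrete, commutative, smooth $\Fp$-algebra of dimension $\delta$. Then $\TC(R)\to L^f_{n+1}\TC(R)$ is bijective on $\pi_i$ for $i>\delta$ and injective for $i=\delta$. The same holds for $\K(R)_{(p)}$ if $\pi_0R$ is commutative and $p$-complete.
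\end{thm}

\subsection*{Remarks on Earlier Work}

\begin{remark}
What we prove is an effective form of the theorem of Hahn and Wilson, and it does not supersede that theorem. We take the boundedness of $\TR$ from \cite{HW}, and do not reprove it. The $\BPn$-algebra structure in Theorem \ref{thm:range} is used for this purpose alone. For other regular local rings, such as $\mathrm{ko}$ and $\mathrm{tmf}$ at the prime $2$, we obtain the same range only on the assumption that $\TR$ is bounded modulo a complex of type $n+2$ (Theorem \ref{thm:general}).
\end{remark}

\begin{remark}
At height zero, the closest result is Mathew's explicit range for $\TR$ of regular rings of mixed characteristic \cite{Mat}. He deduces a range for the Segal conjecture from it, and Antieau and Nikolaus \cite[Proposition 2.25]{AN} give the general implication from bounded $\TR$ to the Segal conjecture. Theorem \ref{thm:tr} is a quantitative statement in the opposite direction. Its proof uses the Cartier module structure on $\TR$ studied in \cite{AN}.
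\end{remark}

\begin{remark}
The proof of the Segal conjecture in \cite[\S4]{HW} goes through a filtration with polynomial associated graded. Ours uses the Frobenius on Hochschild homology with coefficients, which goes back to Lindenstrauss and McCarthy \cite{LM}, in the form given by Krause, McCandless and Nikolaus \cite{KMN}. A full calculation such as \cite{AK} should give another route to the bound for $\BPn$ itself. The only calculation that we need for Theorem \ref{thm:segal} is that of the Frobenius on $\THH(\Fp)$.
\end{remark}

\begin{example}
For the Adams summand $\ell$ and $F=V(1)$, which has dimension $2p$, Theorem \ref{thm:segal} says that the Frobenius is bijective in degrees above $2p-2$. This is the range found in \cite{AR}. When $V(2)$ exists it has dimension $2p^2+2p-1$, and Theorem \ref{thm:top} puts the top class of $V(2)\otimes\TC(\ell)$ in degree $2p^2+2p-2$. This is the degree of the class $\lambda_1\lambda_2$ of \cite{AR}.
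\end{example}

\subsection*{Open Questions}

\begin{question}
Is the cokernel in degree zero of $\K(\BPn)_{(p)}\to L^f_{n+1}\K(\BPn)_{(p)}$ exactly $\Q_p/\Z_p$? It is when $n=0$.
\end{question}

\begin{question}
What is the range for regular rings with several simple modules? We use locality in Lemma \ref{lem:top}, to see that top degrees add.
\end{question}

\subsubsection*{Conventions and notation}
\begin{itemize}
\item We fix a prime $p$ and an integer $n\ge0$. All spectra, including finite complexes and $K$-theory spectra, are $p$-local. We use connective $K$-theory.
\item $\BPn$ is any $\E_3$-$\mathrm{MU}$-algebra form in the sense of \cite[\S2]{HW}.
\item Cyclotomic spectra, $\TR$ and $\TC$ are $p$-typical and $p$-complete, as in \cite[\S3.2]{HW}. In \S\ref{sec:segal} and \S\ref{sec:transfer} we do not complete $\THH$. This makes no difference after tensoring with a complex of positive type.
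\item We write $\tp Y=\sup\{i:\pi_iY\ne0\}$, and call $Y$ \textbf{$e$-truncated} if $\tp Y\le e$. We call $Y$ \textbf{$\pi$-finite} if $\bigoplus_i\pi_iY$ is a finite group.
\item For a cyclotomic spectrum $X$ we put $\Phi(X)=\fib(\varphi\colon X\to X^{tC_p})$.
\item An object $M$ of a stable category is \textbf{built from $N$ in degrees $\le t$} if it has a finite filtration with quotients of the form $\Sigma^jN$, $j\le t$.
\end{itemize}

\section{The Segal Range}\label{sec:segal}

We compare the Frobenius of $R$ with that of its residue field by allowing coefficients in a bimodule. Cyclic invariance then moves the problem from $R$ to $\Fp$.

\subsection{Background: Hochschild Homology with Coefficients}

\begin{recollection}\label{rec:kmn}
Let $R$ be an $\E_1$-ring and $M$ an $R$-bimodule. By \cite[Theorem D]{KMN}, the spectrum $X_m=\THH(R;M^{\otimes_Rm})$ has an action of $C_m$ by rotation, and there are $C_m$-equivariant maps
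\[
\varphi\colon X_m\to (X_{pm})^{tC_p},
\]
natural in the pair $(R,M)$. The map for $(R,M)$ at level $m$ is the map for $(R,M^{\otimes_Rm})$ at level $1$. When $M=R$, it is the cyclotomic Frobenius.
\end{recollection}

\begin{definition}
We put
\[
\Phi_R(M)=\fib\left(\varphi\colon\THH(R;M)\to\THH(R;M^{\otimes_Rp})^{tC_p}\right).
\]
\end{definition}

The next two lemmas are standard.

\begin{lemma}\label{lem:exact}
The functor $\Phi_R$ is exact. In particular, if $R$ is connective and $F$ is a finite complex of positive type, then $\Phi(F\otimes\THH(R))\simeq\Phi_R(F\otimes R)$.
\end{lemma}
\begin{proof}
The source of $\varphi$ is exact in $M$. For the target we argue as in \cite[Proposition III.1.1]{NS}. A cofiber sequence $M'\to M\to M''$ gives a finite $C_p$-equivariant filtration of $\THH(R;M^{\otimes_Rp})$, whose first and last quotients are the corresponding spectra for $M'$ and $M''$. Each other quotient is a sum indexed by words of length $p$ in which both $M'$ and $M''$ occur. The group $C_p$ permutes these words freely, so the Tate construction of such a quotient vanishes. The last claim holds because exact functors commute with tensoring by finite complexes.
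\end{proof}

\begin{lemma}[Cyclic invariance]\label{lem:cyclic}
Let $P$ be an $(R,S)$-bimodule and $Q$ an $(S,R)$-bimodule. There is an equivalence
\[
\Phi_R(P\otimes_SQ)\simeq\Phi_S(Q\otimes_RP),
\]
natural in the quadruple $(R,S,P,Q)$.
\end{lemma}
\begin{proof}
Apply Recollection \ref{rec:kmn} to the ring $R\times S$ and the bimodule $P\oplus Q$. At level $2$, the map $\varphi$ is the direct sum of the Frobenius maps for $(R,P\otimes_SQ)$ and $(S,Q\otimes_RP)$. It is $C_2$-equivariant, and the generator of $C_2$ exchanges the two summands.
\end{proof}

\begin{recollection}\label{rec:fp}
On homotopy groups, the Frobenius of $\THH(\Fp)$ is the inclusion $\Fp[\mu]\to\Fp[\mu^{\pm1}]$, where $|\mu|=2$ \cite[\S IV.4]{NS}. Hence $\tp\Phi_{\Fp}(\Fp)=-3$.

More generally, let $k$ be a smooth $\Fp$-algebra of dimension $\delta$. Then the Frobenius is identified with the inclusion $\Omega^*_k[\mu]\to\Omega^*_k[\mu^{\pm1}]$, so that $\Phi_k(k)$ is $(\delta-3)$-truncated; see \cite[Proposition 6.6]{Hes} and \cite[Corollary 8.18]{BMS}.
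\end{recollection}

\subsection{Regular Local Rings}

In this subsection $R$ is regular local. The $\Fp$-bimodule $\Fp\otimes_R\Fp$ is $\pi$-finite, because $\Fp$ is perfect over $R$. We put
\[
a=\tp(\Fp\otimes_R\Fp).
\]
For $R=\BPn$ this is $\sum_{i=0}^n(2p^i-1)$.

\begin{lemma}\label{lem:top}
Let $G$ be an exact functor from $R$-bimodules to spectra, and suppose that $c=\tp G(\Fp)$ is finite. For every nonzero $\pi$-finite bimodule $M$,
\[
\tp G(M)=c+\tp M.
\]
\end{lemma}
\begin{proof}
The finite ring $(\pi_0R)/p$ is local with residue field $\Fp$. So every $\pi_0R$-bimodule of $p$-power order has a finite filtration with quotients $\Fp$. Put $t=\tp M$. The Postnikov filtration shows that $M$ is built from $\Fp$ in degrees $\le t$, whence $\tp G(M)\le c+t$.

Now choose a sub-bimodule $\Fp\subseteq\pi_tM$. It gives a map $\Sigma^t\Fp\to M$ whose cofiber $M'$ is $\pi$-finite and $t$-truncated. By what we have just shown, $\pi_{c+t+1}G(M')=0$. The nonzero group $\pi_{c+t}G(\Sigma^t\Fp)$ therefore injects into $\pi_{c+t}G(M)$.
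\end{proof}

\begin{proposition}\label{prop:formula}
For every nonzero $\pi$-finite $R$-bimodule $M$,
\[
\tp\Phi_R(M)=\tp(M\otimes_R\Fp)-3.
\]
\end{proposition}
\begin{proof}
Write the $R$-bimodule $\Fp$ as $\Fp\otimes_{\Fp}\Fp$, the tensor product of an $(R,\Fp)$-bimodule and an $(\Fp,R)$-bimodule. Lemma \ref{lem:cyclic} gives
\[
\Phi_R(\Fp)\simeq\Phi_{\Fp}(\Fp\otimes_R\Fp).
\]
The ring $\Fp$ is itself regular local. Applying Lemma \ref{lem:top} to $\Phi_{\Fp}$, and using Recollection \ref{rec:fp}, we find that $\tp\Phi_R(\Fp)=a-3$. Two more applications of Lemma \ref{lem:top} give
\[
\tp\Phi_R(M)=a-3+\tp M\qquad\text{and}\qquad\tp(M\otimes_R\Fp)=a+\tp M.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:segal}]
The bimodule $M=F\otimes R$ is bounded, and has finite homotopy groups since $F$ has positive type. We have $M\otimes_R\Fp\simeq F\otimes\Fp$, whose top degree is $\dim F$. Now apply Lemma \ref{lem:exact} and Proposition \ref{prop:formula}.
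\end{proof}

\subsection{Algebras over $\BPn$}

The same argument bounds the Segal range of any $\BPn$-algebra by that of its special fiber.

\begin{proposition}\label{prop:fiber}
Let $R$ be a connective $\E_1$-$\BPn$-algebra, and put $k=R\otimes_{\BPn}\Fp$. Suppose that $\Phi_k(k)$ is $e$-truncated. Then $\Phi(F\otimes\THH(R))$ is $(e+\dim F)$-truncated for every finite complex $F$ of type at least $n+1$.
\end{proposition}
\begin{proof}
Write $B=\BPn$, $a=\tp(\Fp\otimes_B\Fp)$ and $d=\dim F$. The functor $R\otimes_B(-)$, from $B$-modules to $R$-bimodules, is monoidal and preserves colimits. It carries the algebra $\Fp$ to $k$, and the bimodule $\Fp\otimes_B\Fp$ to $k\otimes_Rk$.

As an $\Fp$-bimodule in $B$-modules, $\Fp\otimes_B\Fp$ is built from $\Fp$ in degrees $\le a$, by its Postnikov filtration. So the $k$-bimodule $k\otimes_Rk$ is built from $k$ in degrees $\le a$. By Lemmas \ref{lem:exact} and \ref{lem:cyclic},
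\[
\Phi_R(k)\simeq\Phi_k(k\otimes_Rk)
\]
is $(e+a)$-truncated.

Lemma \ref{lem:top}, applied to the functor $(-)\otimes_B\Fp$, gives $\tp(F\otimes B)=d-a$. Thus the $B$-module $F\otimes B$ is built from $\Fp$ in degrees $\le d-a$, and the $R$-bimodule $F\otimes R$ is built from $k$ in degrees $\le d-a$. It follows that $\Phi_R(F\otimes R)$ is $(e+d)$-truncated.
\end{proof}

\section{From the Frobenius to $\TR$}\label{sec:tr}

We now prove Theorem \ref{thm:tr}. If $\TR(X)$ had a top homotopy group in too high a degree, we would find a quotient of the next homotopy group on which the Verschiebung is invertible. We show that this contradicts the completeness of $\TR(X)$.

\subsection{Background: Operators on $\TR$}

Fix a bounded below cyclotomic spectrum $X$, and put $T=\TR(X)$.

\begin{recollection}\label{rec:tr}
We have $T=\lim_j\TR^j$, where $\TR^0=X$ and, for $j\ge1$,
\[
\TR^j=X\times_{X^{tC_p}}(\TR^{j-1})^{hC_p}.
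\]
See \cite[\S3.2]{HW} and \cite[\S3]{AN}. In the limit,
\[
T\simeq X\times_{X^{tC_p}}T^{hC_p}.
\]
The projection $\bar\Fr\colon T\to T^{hC_p}$ is $S^1$-equivariant for the residual action on the target. It is a base change of $\varphi$, so its fiber is $\Phi(X)$. The norm map, paired with the zero map to $X$, defines an $S^1$-equivariant map $\bar\Ve\colon T_{hC_p}\to T$ with $\bar\Fr\bar\Ve=\mathrm{Nm}$.

We write $\Fr$ and $\Ve$ for the composites $T\to T^{hC_p}\to T$ and $T\to T_{hC_p}\to T$. Since $C_p\subset S^1$ acts trivially on homotopy groups, $\Fr\Ve=p$ on $\pi_*T$.
\end{recollection}

\begin{definition}
For a spectrum $Y$ with $S^1$-action, let $\dd\colon\pi_iY\to\pi_{i+1}Y$ be induced by
\[
\Sigma Y\to\Sigma Y_{hS^1}\xrightarrow{\ \mathrm{Nm}\ }Y^{hS^1}\to Y.
\]
This operator is natural in $Y$. Up to sign and multiplication by $\eta$, it is the usual operator given by the fundamental class of $S^1$. We use this normalization so that the following lemma holds as stated when $p=2$.
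\end{definition}

\begin{lemma}\label{lem:fdv}
On $\pi_*T$ we have $\Fr\dd\Ve=\dd$.
\end{lemma}
\begin{proof}
Let $x\in\pi_*T$ have image $\bar x\in\pi_*T_{hC_p}$. Since $\bar\Fr$ and $\bar\Ve$ are equivariant, $\Fr\dd\Ve x$ is the image in $\pi_*T$ of $\dd(\mathrm{Nm}\,\bar x)\in\pi_*T^{hC_p}$. Here $\dd$ is formed using the action of $S^1/C_p$. The norm for $S^1$ is the composite of the norms for $C_p$ and $S^1/C_p$, so this image is $\dd x$.
\end{proof}

\begin{lemma}\label{lem:complete}
For every $i$, the inverse limit of $\cdots\xrightarrow{\Ve}\pi_iT\xrightarrow{\Ve}\pi_iT$ is zero.
\end{lemma}
\begin{proof}
Set $\TR^j=0$ for $j<0$. The formula that defines $\Ve$ also gives maps $\TR^{j-1}\to\TR^j$. These form a map of towers with limit $\Ve$. We obtain a double tower $(m,j)\mapsto\TR^{j-m}$, in which $m$ is lowered by $\Ve$ and $j$ by restriction. Taking the limit first over $j$ gives $\lim(\cdots\xrightarrow{\Ve}T\xrightarrow{\Ve}T)$. Taking it first over $m$ gives zero. The claim follows from the Milnor sequence.
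\end{proof}

\subsection{Proof of Theorem \ref{thm:tr}}

Suppose that $D=\tp T$ is at least $e+3$. Put $M=\pi_DT\ne0$ and $N=\pi_{D-1}T$, and choose $r\ge1$ with $p^r\pi_*T=0$.

For each $s\ge1$, iterating $\bar\Fr$ gives an $S^1$-equivariant map
\[
\bar\Fr^s\colon T\to T^{hC_{p^s}}.
\]
Its fiber is an extension of the spectra $\Phi(X)^{hC_{p^i}}$ for $0\le i<s$, and is therefore $e$-truncated. Since $D-1\ge e+2$, the map $\bar\Fr^s$ is bijective on $\pi_D$ and $\pi_{D-1}$. We also have $\pi_DT^{hC_{p^s}}=M$, because $T$ is $D$-truncated. In particular, $\Fr\colon M\to M$ is bijective.

\begin{lemma}\label{lem:kernel}
The operator $\dd\colon N\to M$ carries the kernel of $\Fr^r\colon N\to N$ isomorphically onto $M$.
\end{lemma}
\begin{proof}
Let $G=C_{p^r}$. The top Postnikov layer of $T$ gives an $S^1$-equivariant cofiber sequence $\Sigma^DM\to T\to\tau_{\le D-1}T$, with trivial action on $M$. Taking homotopy fixed points, we obtain an exact sequence
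\[
0\to H^1(G;M)\to\pi_{D-1}T^{hG}\to N.
\]
Under the bijection $\bar\Fr^r\colon N\to\pi_{D-1}T^{hG}$, the last map becomes $\Fr^r$. So $\bar\Fr^r$ identifies the kernel of $\Fr^r$ with $H^1(G;M)$.

By naturality of $\dd$, it remains to show that
\[
\dd\colon H^1(G;M)=\pi_{-1}M^{hG}\to\pi_0M^{hG}=M
\]
is bijective. The residual circle acts on $M^{hG}=\mathrm{map}(BG_+,M)$ through its action on $BG$. An orbit $S^1/G\to BG$ of this action represents a generator of $\pi_1BG=G$, and $\eta$ acts by zero on $M^{hG}$. Hence, up to sign, $\dd$ is the map $\mathrm{Hom}(G,M)\to M$ given by evaluation at a generator. It is bijective because $p^rM=0$.
\end{proof}

Let $Z\subseteq N$ be the kernel of $\dd$. By Lemma \ref{lem:fdv}, we have $\dd\Ve=\Fr^{-1}\dd$ as maps $N\to M$. By Lemma \ref{lem:kernel}, $\dd$ is surjective. We therefore have a short exact sequence of groups with an endomorphism
\[
0\to(Z,\Ve)\to(N,\Ve)\xrightarrow{\ \dd\ }(M,\Fr^{-1})\to0.
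\]

We claim that $\Ve^r=0$ on $Z$. For $z\in Z$ we have $\Fr^r\Ve^rz=p^rz=0$, so $\Ve^rz$ lies in the kernel of $\Fr^r$. It also lies in $Z$, and so it vanishes by Lemma \ref{lem:kernel}.

Thus $\lim^1(Z,\Ve)=0$, and the map
\[
\lim(N,\Ve)\to\lim(M,\Fr^{-1})\cong M
\]
is surjective. Its source is zero by Lemma \ref{lem:complete}. This contradicts $M\ne0$, and proves Theorem \ref{thm:tr}.\qed

\section{The Transfer}\label{sec:transfer}

Throughout this section $R$ is regular local. We show that the cofiber of the transfer from $\Fp$ to $R$ obeys the same Segal bound as $R$ does. Theorem \ref{thm:top} then follows from Theorem \ref{thm:tr}.

\subsection{The Cofiber of the Transfer}

It is convenient to describe the transfer by a map of rings.

\begin{construction}\label{con:transfer}
Let $P$ denote $\Fp$, regarded as an $(R,\Fp)$-bimodule. It is perfect over $R$. Write $P^\vee$ for its $R$-linear dual and $A=P^\vee\otimes_RP=\mathrm{End}_R(P)^{\mathrm{op}}$, and put
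\[
\Lambda=\mathrm{End}_R(R\oplus P)^{\mathrm{op}}=\begin{pmatrix}R&P\\P^\vee&A\end{pmatrix}.
\]
The right actions on $R$ and $P$ give a map of $\E_1$-rings $B:=R\times\Fp\to\Lambda$. Let $\eps$ and $\eps'$ be the idempotents of $B$ that correspond to $R$ and $\Fp$.

The modules $R$ and $R\oplus P$ generate the same thick subcategory. So $\Lambda\eps\otimes_R\eps\Lambda\to\Lambda$ is an equivalence, and the first component of
\[
\THH(R)\oplus\THH(\Fp)\simeq\THH(B)\to\THH(\Lambda)
\]
is an equivalence of cyclotomic spectra. The second component then defines the \textbf{transfer} $\THH(\Fp)\to\THH(R)$.

The same construction in $K$-theory gives the map $\K(\Fp)\to\K(R)$ induced by restriction of scalars. The two transfers are compatible with the cyclotomic trace, by naturality.
\end{construction}

\begin{proposition}\label{prop:cofiber}
Let $X$ be the cofiber of the transfer $\THH(\Fp)\to\THH(R)$. Let $F$ be a finite complex of positive type with $F\otimes R$ bounded, and put $d=\dim F$. Then $\Phi(F\otimes X)$ is $(d-3)$-truncated.
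\end{proposition}
\begin{proof}
Regard $\Fp$ as a summand of the $B$-bimodule $B$. On the fibers of the Frobenius maps, the transfer is the composite
\[
\Phi_B(\Fp)\xrightarrow{\ \alpha\ }\Phi_\Lambda(\Lambda\otimes_B\Fp\otimes_B\Lambda)\xrightarrow{\ \beta\ }\Phi_\Lambda(\Lambda).
\]
It suffices to show that the cofibers of $F\otimes\alpha$ and $F\otimes\beta$ are both $(d-3)$-truncated. We will use that $A$ is $\pi$-finite and $0$-truncated, and that the unit $\Fp\to A$ is bijective on $\pi_0$. Its cofiber $\bar A$ is thus $\pi$-finite and $(-1)$-truncated.

To identify $\alpha$, apply the naturality in Lemma \ref{lem:cyclic} to the map of quadruples
\[
(B,\,B,\,\Fp,\,B)\to(B,\,\Lambda,\,\Fp\otimes_B\Lambda,\,\Lambda).
\]
It shows that $\alpha$ is equivalent to the result of applying $\Phi_B$ to the unit
\[
\Fp\to\Fp\otimes_B\Lambda=\eps'\Lambda=P^\vee\oplus A.
\]
The summand $P^\vee$ is an $(\Fp,R)$-bimodule. Both $\THH(B;P^\vee)$ and $P^\vee\otimes_BP^\vee$ vanish, so $\Phi_B(P^\vee)=0$. The cofiber of $F\otimes\alpha$ is therefore $\Phi_{\Fp}(F\otimes\bar A)$. This is $(d-4)$-truncated, by Proposition \ref{prop:formula} for the ring $\Fp$.

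To identify $\beta$, note that any $\Lambda$-bimodule $M$ is equivalent to $\Lambda\eps\otimes_R\eps M$. So Lemma \ref{lem:cyclic} gives a natural equivalence $\Phi_\Lambda(M)\simeq\Phi_R(\eps M\eps)$. Under it, $\beta$ is obtained by applying $\Phi_R$ to the evaluation map
\[
P\otimes_{\Fp}P^\vee\to R.
\]
Let $C$ be the cofiber of this map of $R$-bimodules. The bimodule $F\otimes C$ is $\pi$-finite, because $F\otimes R$ is $\pi$-finite and $P^\vee$ is a perfect right $R$-module.

After applying $(-)\otimes_R\Fp$, evaluation becomes a map $A\to\Fp$. By the triangle identity, this map is a retraction of the unit. Hence $C\otimes_R\Fp\simeq\Sigma\bar A$ is $0$-truncated, and $(F\otimes C)\otimes_R\Fp$ is $d$-truncated. By Proposition \ref{prop:formula}, the cofiber $\Phi_R(F\otimes C)$ of $F\otimes\beta$ is $(d-3)$-truncated.
\end{proof}

\subsection{Proof of Theorem \ref{thm:top}}

We prove a slightly stronger statement, which we will need in the next section.

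\begin{proposition}\label{prop:both}
Let $R$, $F$ and $d$ be as in Theorem \ref{thm:top}, and let $X$ be the cofiber of the transfer. Then the four spectra
\[
F\otimes\TR(R),\qquad F\otimes\TC(R),\qquad F\otimes\TR(X),\qquad F\otimes\TC(X)
\]
are $(d-1)$-truncated.
\end{proposition}
\begin{proof}
The cyclotomic spectra $F\otimes\THH(R)$ and $F\otimes X$ are bounded below. The first has bounded $\TR$ by hypothesis. So does the second, since $\TR(\Fp)\simeq\Z_p$. In both cases $\pi_*\TR$ is killed by a power of $p$, because $F$ is. By Theorem \ref{thm:segal} and Proposition \ref{prop:cofiber}, we may apply Theorem \ref{thm:tr} with $e=d-3$. This gives the claim for $\TR$. It follows for $\TC$, which is the fiber of $1-\Fr$ on $\TR$.
\end{proof}

Since $\pi_d(F\otimes\TC(X))=0$, the transfer is injective on $\pi_{d-1}(F\otimes\TC(-))$. To finish the proof of Theorem \ref{thm:top}, we compute its source. We have $\TC(\Fp)\simeq\Z_p\oplus\Sigma^{-1}\Z_p$ \cite[\S IV.4]{NS}. The integral homology of $F$ consists of finite $p$-groups. It therefore vanishes in degrees $\ge d$, and the $p$-torsion subgroup of $H_{d-1}(F;\Z_p)$ is $H_d(F;\Fp)\ne0$. Thus $\pi_{d-1}(F\otimes\TC(\Fp))\cong H_{d-1}(F;\Z_p)$ is nonzero.\qed

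\section{The Lichtenbaum--Quillen Range}\label{sec:lq}

We write $\Gamma Y$ for the fiber of $Y\to L^f_{n+1}Y$.

\subsection{Background: Finite Localization and Discrete Rings}

\begin{recollection}\label{rec:gamma}
We have $\Gamma Y\simeq\Gamma S^0\otimes Y$, and $\Gamma S^0$ is a sequential colimit of the Spanier--Whitehead duals of generalized Moore spectra $S^0/(p^{i_0},\dots,v_{n+1}^{i_{n+1}})$ \cite[\S4 and \S7]{HS}. Each of these duals has type $n+2$ and dimension $0$. Consequently, if $F\otimes Y$ is $(c+\dim F)$-truncated for all $F$ of type $n+2$, then $\Gamma Y$ is $c$-truncated. Note also that $\Gamma$ inverts mod $p$ equivalences.
\end{recollection}

\begin{lemma}\label{lem:torsion}
If $Y/p$ is $e$-truncated, then $\Gamma Y\simeq\fib(Y\to Y[1/p])$, and this spectrum is $(e-1)$-truncated.
\end{lemma}
\begin{proof}
Let $Y'=\fib(Y\to Y[1/p])$. Its homotopy groups are $p$-power torsion, and $Y'/p\simeq Y/p$. A nonzero element of order $p$ in $\pi_iY'$ gives a nonzero element of $\pi_{i+1}(Y'/p)$, so $Y'$ is $(e-1)$-truncated. It therefore lies in the localizing subcategory generated by $\Fp$, and is $L^f_{n+1}$-acyclic. Since $Y[1/p]$ is $L^f_{n+1}$-local, we conclude that $\Gamma Y\simeq Y'$.
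\end{proof}

In particular $\Gamma\K(\Fp)\simeq\Sigma^{-1}\Q_p/\Z_p$, and the trace induces an isomorphism from $\pi_{-1}\Gamma\K(\Fp)$ to $\pi_{-1}\Gamma\TC(\Fp)$.

\begin{recollection}\label{rec:inputs}
We use the following published results.
\begin{enumerate}[(a)]
\item (Hahn--Wilson \cite[Theorem 3.3.4]{HW}; Mathew, in \cite[Proposition 3.3.7]{HW}.) Let $F$ have type $n+2$. Then $F\otimes\TR(\BPn)$ is bounded. If $R$ is a connective $\E_1$-$\BPn$-algebra and $\Phi(F\otimes\THH(R))$ is bounded above, then $F\otimes\TR(R)$ is bounded.
\item (Dundas--Goodwillie--McCarthy \cite{DGM}.) For a connective $\E_1$-ring $R$, put $Y(R)=\fib(\K(R)\to\TC(R))$. Then $Y(R)\to Y(\pi_0R)$ is a mod $p$ equivalence.
\item (Clausen--Mathew--Morrow \cite[Theorem C]{CMM}.) Let $A$ be a commutative ring, henselian along $(p)$, with $A/p$ of finite Krull dimension. Suppose that $[\kappa:\kappa^p]\le p^\delta$ for every residue field $\kappa$ of $A/p$. Then $\K(A)/p\to\TC(A)/p$ is an equivalence in degrees $\ge\max(\delta,1)$.
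\item (Voevodsky--Rost and Rosenschon--{\O}stv{\ae}r; see \cite{RO} and \cite[Theorem 1.2]{CM}.) The map $\K(\Q)/p\to L_1^f\K(\Q)/p$ is bijective on $\pi_i$ for $i\ge1$ and injective for $i=0$.
\end{enumerate}
\end{recollection}

\subsection{Proofs of Theorems \ref{thm:range} and \ref{thm:smooth}}

The following result makes no reference to $\BPn$.

\begin{theorem}\label{thm:general}
Let $R$ be regular local of fp-type at most $n$, and suppose that $F\otimes\TR(R)$ is bounded for some $F$ of type $n+2$.
\begin{enumerate}[{\rm(i)}]
\item The spectrum $\Gamma\TC(R)$ is $(-1)$-truncated, and the transfer embeds $\Q_p/\Z_p$ in its $\pi_{-1}$.
\item The same holds for $\Gamma\K(R)$ if $\pi_0R$ is $\Z_{(p)}$ or is commutative and $p$-complete.
\end{enumerate}
\end{theorem}
\begin{proof}
By the thick subcategory theorem, $F\otimes R$ and $F\otimes\TR(R)$ are bounded for every $F$ of type $n+2$. Let $X$ be the cofiber of the transfer. By Proposition \ref{prop:both} and Recollection \ref{rec:gamma}, both $\Gamma\TC(R)$ and $\Gamma\TC(X)$ are $(-1)$-truncated. The vanishing of $\pi_0\Gamma\TC(X)$ shows that
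\[
\Q_p/\Z_p\cong\pi_{-1}\Gamma\TC(\Fp)\to\pi_{-1}\Gamma\TC(R)
\]
is injective. This proves (i).

For (ii), we first show that $\Gamma Y(\pi_0R)$ is $(-1)$-truncated. If $\pi_0R$ is commutative and $p$-complete, then $Y(\pi_0R)/p$ is $0$-truncated by Recollection \ref{rec:inputs}(c), and Lemma \ref{lem:torsion} applies.

Suppose instead that $\pi_0R=\Z_{(p)}$. By Recollection \ref{rec:inputs}(d), the fiber of $\K(\Q)\to L^f_1\K(\Q)$ is $(-1)$-truncated modulo $p$. The target of this map is $L^f_{n+1}$-local, so Lemma \ref{lem:torsion} shows that $\Gamma\K(\Q)$ is $(-2)$-truncated. Quillen's localization sequence
\[
\K(\Fp)\to\K(\Z_{(p)})\to\K(\Q)
\]
then shows that $\Gamma\K(\Z_{(p)})$ is $(-1)$-truncated. So is $\Gamma\TC(\Z_{(p)})$, by (i). Indeed, $\Z_{(p)}=\mathrm{BP}\langle0\rangle$ has bounded $\TR$ modulo complexes of type $2$, and hence modulo complexes of any larger type. The fiber $\Gamma Y(\Z_{(p)})$ is therefore $(-1)$-truncated as well.

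In either case, Recollection \ref{rec:inputs}(b) gives a fiber sequence
\[
\Gamma Y(\pi_0R)\to\Gamma\K(R)\to\Gamma\TC(R),
\]
so $\Gamma\K(R)$ is $(-1)$-truncated. Finally, the composite
\[
\pi_{-1}\Gamma\K(\Fp)\to\pi_{-1}\Gamma\K(R)\to\pi_{-1}\Gamma\TC(R)
\]
is the injection of (i), because the trace commutes with the transfer. The first map is thus injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
Let $F$ have type $n+2$. By Theorem \ref{thm:segal}, $\Phi(F\otimes\THH(R))$ is bounded above. So $F\otimes\TR(R)$ is bounded by Recollection \ref{rec:inputs}(a), and Theorem \ref{thm:general} applies.
\end{proof}

The theorem stated at the start of the paper is the long exact sequence of $\Gamma\K(R)\to\K(R)\to L^f_{n+1}\K(R)$ for $R=\BPn$. Since $\K(R)$ is connective, the cokernel in degree zero is $\pi_{-1}\Gamma\K(R)$.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
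Let $F$ have type $n+2$ and dimension $d$. By Recollection \ref{rec:fp} and Proposition \ref{prop:fiber}, $\Phi(F\otimes\THH(R))$ is $(\delta+d-3)$-truncated. Hence $F\otimes\TR(R)$ is bounded, by Recollection \ref{rec:inputs}(a). By Theorem \ref{thm:tr} it is $(\delta+d-1)$-truncated, and so is $F\otimes\TC(R)$. Recollection \ref{rec:gamma} now shows that $\Gamma\TC(R)$ is $(\delta-1)$-truncated, which is the first claim.

Suppose that $\pi_0R$ is commutative and $p$-complete. Its reduction modulo $p$ is the smooth algebra $R\otimes_{\BPn}\Fp$. By Recollection \ref{rec:inputs}(b,c), the spectrum $Y(R)/p$ is $(\max(\delta,1)-1)$-truncated. Lemma \ref{lem:torsion} shows that $\Gamma Y(R)$ is $(\delta-1)$-truncated, and therefore so is $\Gamma\K(R)$.
\end{proof}

\subsection{Two Consequences}

We first record the range in which inverting $v_{n+1}$ has no effect.

\begin{corollary}
Let $R$ be as in Theorem \ref{thm:general}(ii), and let $F$ be a complex of type $n+1$ with a $v_{n+1}$ self-map $v$. Then the fiber of
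\[
F\otimes\K(R)\to F[v^{-1}]\otimes\K(R)
\]
has its highest nonzero homotopy group in degree $\dim F-1$.
\end{corollary}
\begin{proof}
Since $F[v^{-1}]\simeq L^f_{n+1}F$, the fiber is $F\otimes\Gamma\K(R)$. Put $d=\dim F$ and $G=\pi_{-1}\Gamma\K(R)$. By the Atiyah--Hirzebruch spectral sequence, the fiber is $(d-1)$-truncated and its $\pi_{d-1}$ is $H_d(F;G)$. This group is nonzero, because $H_d(F;\Fp)\ne0$ and $G$ contains an element of order $p$.
\end{proof}

The injectivity of the transfer also gives the range for the periodic ring $L^f_nR$. For example, taking $R=k(n)$ with $n\ge1$, the following applies to the Morava $K$-theory $K(n)$.

\begin{corollary}
Let $R$ be as in Theorem \ref{thm:general}(ii). Then
\[
\pi_i\K(L^f_nR)\to\pi_iL^f_{n+1}\K(L_n^fR)
\]
is bijective for $i\ge1$ and injective for $i=0$.
\end{corollary}
\begin{proof}
We follow the d\'evissage argument of \cite{BL}. The kernel of $\mathrm{Perf}(R)\to\mathrm{Perf}(L^f_nR)$ is the thick subcategory generated by $F\otimes R$, for $F$ of type $n+1$. Its objects are $\pi$-finite. Conversely, every $\pi$-finite module is built from $\Fp$, which is perfect and $L_n^f$-acyclic. So the kernel is the category of $\pi$-finite modules.

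This category has a bounded $t$-structure, whose heart is a finite length category with the single simple object $\Fp$. Its $K$-theory is $\K(\Fp)$, by the theorem of the heart \cite{Bar} and Quillen's d\'evissage, and its $\K_{-1}$ vanishes by \cite{AGH}. We obtain a cofiber sequence
\[
\Gamma\K(\Fp)\to\Gamma\K(R)\to\Gamma\K(L^f_nR).
\]
By Theorem \ref{thm:general}, the first two terms are $(-1)$-truncated and the first map is injective on $\pi_{-1}$. The third term is therefore $(-1)$-truncated.
\end{proof}

\end{document}
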